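\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calE}{\mathcal E}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\mult}{mult}

\numberwithin{equation}{section}
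\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[The strong Frey--Mazur conjecture in characteristic $p$]{The Strong Frey--Mazur Conjecture over Function Fields of Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve $B$ over a field of characteristic $p$. Let $E_1$ and $E_2$ be elliptic curves over $K$, not both isotrivial. Suppose that $E_1[N]$ and $E_2[N]$ are isomorphic Galois modules, where $N$ is prime to $p$ and exceeds $c(p)$ times the gonality of $B$. Then $E_1$ and $E_2$ are isogenous over $K$. The bound does not involve the genus of $B$, and nothing is assumed about bad reduction.

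This gives the Frey--Mazur conjecture for non-isotrivial elliptic curves over global function fields, with a threshold linear in the degree over $\FF_p(t)$. It also gives a uniform surjectivity theorem for the mod $l$ monodromy of products of elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and put $q=p^2$. For a smooth, projective, geometrically connected curve $B$ over a field $k$, we write $\gon(B)$ for the least degree of a non-constant map $B_{\bar k}\to\PP^1_{\bar k}$. An elliptic curve over $k(B)$ is \emph{isotrivial} if its $j$-invariant lies in $k$. The notation $x\ll y$ means $x\le cy$ for an effectively computable constant $c>0$ that depends only on $p$.

\begin{defn}
Let $K$ be a field of characteristic $p$ and let $N$ be a positive integer prime to $p$. Two elliptic curves $E_1,E_2$ over $K$ are \emph{$N$-congruent} if $E_1[N]$ and $E_2[N]$ are isomorphic as $\Gal(K^{\sep}/K)$-modules.
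\end{defn}

The isomorphism need not respect the Weil pairing, and $N$ need not be prime.

\begin{thm}\label{thm:main}
There is an effectively computable constant $c(p)$ with the following property. Let $B$ be a smooth, projective, geometrically connected curve over a field $k$ of characteristic $p$, and let $E_1,E_2$ be elliptic curves over $K=k(B)$. Suppose:
\begin{itemize}
\item $E_1$ and $E_2$ are not both isotrivial;
\item $E_1$ and $E_2$ are $N$-congruent for some $N>c(p)\gon(B)$ prime to $p$.
\end{itemize}
Then $E_1$ and $E_2$ are isogenous over $K$.
\end{thm}

The Frey--Mazur conjecture, which originates in \cite{mazur}, predicts that $N$-congruent elliptic curves over a number field $K$ are isogenous when $N$ is a large prime. In its strong form, the threshold depends only on $[K:\QQ]$; see the introduction of \cite{BT}. Over function fields, the gonality takes the place of the degree. Bakker and Tsimerman proved the strong form for function fields of characteristic $0$ \cite[Theorem 2]{BT}, and they point out that their proof, which rests on hyperbolic geometry, applies only there. Theorem \ref{thm:main} settles the problem in every positive characteristic. For global fields it reads as follows.

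\begin{cor}\label{cor:global}
Let $K$ be an extension of $\FF_p(t)$ of degree $d$, and let $N>c(p)d$ be prime to $p$. Then a non-isotrivial elliptic curve $E/K$ is determined up to $K$-isogeny by the Galois module $E[N]$.
\end{cor}

\begin{cor}\label{cor:image}
There is a constant $c'(p)$ with the following property. Let $B$ and $K$ be as in Theorem \ref{thm:main}, with $k$ algebraically closed. Let $E_1,\dots,E_n$ be non-isotrivial elliptic curves over $K$, no two of which are isogenous over $\bar K$. Then for every prime $l>c'(p)\gon(B)$, the image of $\Gal(K^{\sep}/K)$ acting on $\prod_iE_i[l]$ is $\SL_2(\FF_l)^n$.
\end{cor}

Corollary \ref{cor:image} is a uniform function field version of Serre's theorem on products of elliptic curves \cite[\S6]{serre}. For complex function fields, see Cojocaru--Saia \cite{CS}.

Here is an outline of the argument. Let $X$ be the modular curve of level $N$. A congruence gives a curve $\Gamma\subset X\times X$, stable under a group $G$ of order about $N^3$, and we must show that the normalization $C$ of $\Gamma/G$ has large gonality. Our substitute for the hyperbolic metric is the fact that $X$ has at least $(p-1)(g_X-1)$ points over $\Fq$, as many as the Drinfeld--Vl\u{a}du\c{t} bound allows asymptotically. There are two cases.

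Suppose first that the components of $\Gamma$ have small degree compared with $g_X$. The rational points of $X$ force such a component to meet its translates under partial Frobenius almost as often as the Hodge index theorem permits. We deduce that $C$ is defined over $\Fq$ and has many $\Fq$-points. This bounds the degrees of the two $j$-invariants in terms of $\gon(C)$. The Riemann hypothesis over $\Fq$ then bounds $N$.

Suppose next that the degree is large, and let $\pi\colon C\to\PP^1$ have small degree. From a weighted sum of graphs of Frobenius, we construct a vector bundle on $X$ whose slope is at most about $(g_X-1)/2$ (Appendix \ref{app}). This gives a vector bundle on $C$, and an estimate for Seshadri constants shows that its direct image under $\pi$ is generically generated by global sections. The Euler characteristic of the direct image is therefore non-negative, which is an upper bound for the genus of $C$. That bound just fails to contradict the lower bound from Riemann--Hurwitz. We close the gap by differentiating the sections once along $\PP^1$.

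\begin{rem}
The closest earlier result in characteristic $p$ is due to Sajadi \cite{sajadi}. It treats semistable non-isotrivial elliptic curves, with a threshold that depends on $p$ and on the genus of $B$. Theorem \ref{thm:main} removes the semistability hypothesis and replaces the genus by the gonality. The two improvements are related: an elliptic curve over $k(t)$ becomes semistable on a cover of bounded gonality, but in general not on one of bounded genus. For a single elliptic curve, uniformity in the gonality was proved by Poonen \cite{poonen}, who counts supersingular points following Ogg \cite{ogg}. The plan of contradicting Riemann--Hurwitz on a product of modular curves is that of \cite{BT}, but we use none of the results of \cite{BT} or \cite{sajadi}.
\end{rem}

\begin{rem}
Our constant $c(p)$ grows very quickly with $p$, and we do not obtain a bound independent of $p$. Nor do we claim that the linear dependence on $\gon(B)$ is optimal. Any two elliptic curves over $\bar\FF_p(t)$ become $N$-congruent over an extension of degree at most $N^3$, so one cannot do better than $\gon(B)^{1/3}$. The proof reaches this exponent in the second case above, but not in the first.
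\end{rem}

\section{Preliminaries}

In this section $k$ is an algebraically closed field of characteristic $p$. We use the same letter for a variety over $\Fq$ and for its base change to $k$, and $F$ denotes its $k$-linear $q$-power Frobenius endomorphism.

We begin with the modular curves. Let $N\ge3$ be prime to $p$. Let $M_N$ be the \'etale group scheme over $\Fq$ with geometric points $(\ZZ/N)^2$ on which Frobenius acts as $-p$, and fix an isomorphism $\bigwedge^2M_N\cong\mu_N$. Let $X(N)^\circ/\Fq$ be the fine moduli scheme of elliptic curves $E$ with an isomorphism $\lambda\colon E[N]\to M_N$ compatible with the Weil pairing, and let $X(N)$ be its smooth compactification. The group $\SL_2(\ZZ/N)$ acts over $\Fq$ on $X(N)$ and on the universal elliptic curve. Its order $s_N$ satisfies $N^3/2\le s_N\le N^3$.

\begin{thm}\label{thm:modular}
The curve $X(N)$ is geometrically connected, and the $j$-map is separable. Moreover:
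\begin{enumerate}
\item its cusps correspond, equivariantly, to the primitive vectors of $(\ZZ/N)^2$ up to sign;
\item its canonical degree is $s_N(N-6)/(12N)$;
\item it has $(p-1)s_N/24$ supersingular points, and all of them are defined over $\Fq$.
\end{enumerate}
\end{thm}

For the geometric assertions see \cite{igusa} and \cite[Chapters 10 and 12]{KM}. For this form over $\Fq$ and the rationality of its supersingular points, see \cite[\S3]{poonen} and \cite[Lemma 3.21]{BGGP}. The abundance of $\Fq$-points on modular curves goes back to \cite{ihara,TVZ}.

Gonality is unchanged by an extension of algebraically closed fields. If $C'\to C$ is a map of degree $n\geq 1$, then $\gon(C)\le\gon(C')\le n\gon(C)$ \cite[Proposition A.1]{poonen}. The following variant of Ogg's point count does not require the map to $\PP^1$ to be defined over $\Fq$.

\begin{lem}\label{lem:points}
Let $C/\Fq$ be a smooth, projective, geometrically connected curve. Then $\#C(\Fq)\le(q+1)\gon(C)$.
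\end{lem}

\begin{proof}
Let $\pi\in k(C)$ have degree $\gon(C)$. By minimality $\pi$ is not a $p$th power. After a M\"obius transformation, it has no pole on $C(\Fq)$. Let $\pi'$ be obtained from $\pi$ by applying $a\mapsto a^q$ to the constants. Then $\pi'$ is not a $p$th power, so $\pi^q-\pi'\ne0$. This function has degree at most $(q+1)\gon(C)$ and vanishes on $C(\Fq)$.
\end{proof}

\begin{lem}\label{lem:index}
Let $B/k$ be a smooth, projective, connected curve, and let $E/k(B)$ be a non-isotrivial elliptic curve. For $N\ge3$ prime to $p$, the image $H$ of the Galois action on $E[N]$ has index at most $60p\gon(B)$ in $\SL_2(\ZZ/N)$.
\end{lem}

\begin{proof}
The curve $E$ gives a non-constant map $B\to X(N)/H$. The target has at least $(p-1)s_N/(24|H|)$ points over $\Fq$. Apply Lemma \ref{lem:points} and the inequality $24(q+1)/(p-1)\le60p$.
\end{proof}

Over the fixed field $\Fq$, congruences are bounded by a standard application of the Riemann hypothesis; compare \cite[\S2]{deligne2}.

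\begin{lem}\label{lem:weil}
Let $U/\Fq$ be a smooth, affine, geometrically connected curve of genus $g$ with $s$ geometric points at infinity, and let $b\ge\max(1,2g-2+s)$. Let $E_1,E_2$ be non-isotrivial elliptic curves over $U$, semistable at infinity, whose geometric generic fibers are not isogenous. If $N$ is prime to $p$ and $E_1[N]\cong E_2[N]$, then $N\le40pb$.
\end{lem}

\begin{proof}
Fix $l\ne p$ and let $V_i$ be the lisse $\QQ_l$-sheaf given by the first cohomology of $E_i$. It is tame, and its geometric monodromy group is open in $\SL_2(\QQ_l)$ by \cite{igusa}. If $V_1$ and $V_2$ were geometrically isomorphic, they would differ by a character of the constant field, of order at most $2$ because their determinants agree. The Tate isogeny theorem over function fields \cite[Ch.~XII, Th\'eor\`eme 2.5]{MB} rules this out.

Hence $H^2_c(U_{\bar\FF_q},V_i\otimes V_j)$ is $\QQ_l(-2)$ if $i=j$ and is zero otherwise. By the Grothendieck--Ogg--Shafarevich formula, $H^1_c$ has dimension at most $4b+1\le5b$, and by \cite[3.3.1]{deligne1} it has weights at most $3$. For a power $Q$ of $q$, the Frobenius traces $a_i(x)$ therefore satisfy
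\[
\sum_{x\in U(\FF_Q)}\bigl(a_1(x)-a_2(x)\bigr)^2\ge2Q^2-20bQ^{3/2}.
\]
Choose $Q$ with $10b<\sqrt Q\le10pb$. Then $a_1(x)\ne a_2(x)$ for some $x$. These integers are congruent modulo $N$, so $N\le4\sqrt Q\le40pb$.
\end{proof}

The rest of the section takes place in the following setting.

\begin{setup}\label{setup}
Let $n_0=3$ if $p=2$, and $n_0=4$ otherwise. Let $N\ge12$ be a multiple of $n_0$ prime to $p$. Put
\[
X=X(N),\qquad\kappa=\deg\omega_X,\qquad G=\ker\bigl(\SL_2(\ZZ/N)\to\SL_2(\ZZ/n_0)\bigr).
\]
Fix $\alpha\in\GL_2(\ZZ/N)$, and let $G$ act on $Y=X\times X$ by $\gamma(x_1,x_2)=(\gamma x_1,\alpha\gamma\alpha^{-1}x_2)$.
\end{setup}

The group $G$ acts freely on $X^\circ=X(N)^\circ$, and the quotient $X/G\cong X(n_0)$ has at most $6$ cusps. An element of $G$ that fixes the cusp $\pm v$ fixes the vector $v$, since $n_0\ge3$. So the stabilizer of a cusp is a cyclic group of transvections of order $N/n_0$. Theorem \ref{thm:modular} gives
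\begin{equation}\label{eq:numbers}
N^3/96\le|G|\le\kappa\le4|G|,\qquad\#X(\Fq)\ge(p-1)\kappa/2.
\end{equation}

For an $\mathbb R$-divisor $D$ on $Y$, let $e_1(D)$ and $e_2(D)$ be its degrees over the first and second factors. The Hodge index theorem \cite[V, Exercise 1.9]{hartshorne} and the formula for the canonical class give
\begin{equation}\label{eq:hodge}
D^2\le2e_1(D)e_2(D),\qquad K_Y\cdot D=\kappa\bigl(e_1(D)+e_2(D)\bigr).
\end{equation}
If $\Gamma\subset Y$ is a reduced curve with normalization $\tG$ and total $\delta$-invariant $\delta$, then adjunction reads
\begin{equation}\label{eq:adjunction}
\Gamma^2+K_Y\cdot\Gamma=\deg\omega_{\tG}+2\delta,\qquad2\delta\ge\sum_{y\in\Gamma}\mult_y\Gamma\,(\mult_y\Gamma-1).
\end{equation}
Here and below, degrees on a disconnected curve are summed over the components. We write $f=(f_1,f_2)\colon\tG\to Y$ for the natural map, and $h_i=e_i(\Gamma)$.

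\begin{defn}
A reduced curve $\Gamma\subset Y$ is \emph{separable} if $f_1$ and $f_2$ are finite and generically \'etale. It is a \emph{$G$-curve} if $G$ permutes its irreducible components transitively. For a separable $G$-curve we write $\rho\colon\tG\to C=\tG/G$ for the quotient map.
\end{defn}

The curve $C$ is smooth, projective and connected. Since $f_1$ is equivariant, $\rho$ is generically a $G$-torsor, and it is tame. The map $f_i$ induces a map $\varphi_i\colon C\to X/G$ of degree $h_i$.

For a separable curve $\Gamma$, let $r=\deg\omega_{\tG}-\kappa h_2\ge0$ be the degree of the different of $f_2$. By \eqref{eq:hodge} and \eqref{eq:adjunction},
\begin{equation}\label{eq:self}
\Gamma^2=r+2\delta-\kappa h_1,\qquad r+2\delta\le\kappa h_1+2h_1h_2.
\end{equation}

Let $\Phi_1=F\times\mathrm{id}$ and $\Phi_2=\mathrm{id}\times F$ be the partial Frobenius maps of $Y$. They commute with $G$. They are finite flat homeomorphisms of degree $q$, so $\Phi_i^*\Phi_{i*}=q$ on divisors. Thus $U_i=p^{-1}\Phi_{i*}$ preserves intersection numbers. It multiplies $e_i$ by $p$ and divides the other degree by $p$.

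\begin{lem}\label{lem:intersection}
Let $\Gamma\subset Y$ be an irreducible curve that is not a fiber of either projection. For $i\in\{1,2\}$ and $n\ge1$,
\[
\Gamma\cdot\Phi_{i*}^n\Gamma\ge h_i\,\#X(\Fq),\qquad\text{and hence}\qquad\Gamma\cdot U_i^n\Gamma\ge p^{-n}(p-1)\kappa h_i/2.
\]
\end{lem}

\begin{proof}
Take $i=1$. The curves $\Gamma$ and $\Phi_1^n(\Gamma)$ have different ratios $e_1/e_2$, so they are distinct. The intersection number is then the length of the finite scheme
\begin{equation}\label{eq:scheme}
\bigl\{(z,z')\in\tG\times\tG:\ f_1(z)=F^nf_1(z'),\ f_2(z)=f_2(z')\bigr\}.
\end{equation}
If $f_1(z)\in X(\Fq)$, this scheme contains $(z,z)$. There the first equation vanishes to order at least the multiplicity of $z$ in its fiber under $f_1$, so the local length is at least that multiplicity. Now sum over $z$.
\end{proof}

\begin{prop}\label{prop:small}
Let $\Gamma\subset Y$ be an irreducible separable curve with $h_1\le h_2$ and $h_1\le\kappa/(2p^{32})$. Then $\Gamma$ is defined over $\Fq$, and $\#\tG(\Fq)\ge p\kappa h_2/8$.
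\end{prop}

\begin{proof}
For $R\ge2$ and an effective $\mathbb R$-divisor $D$, put $S_R(D)=\sum_{i=0}^{R-1}U_1^iD$. By \eqref{eq:hodge},
\begin{equation}\label{eq:upper}
S_R(D)^2\le4p^Re_1(D)e_2(D).
\end{equation}
Put $\xi=\Gamma\cdot\Phi_{1*}\Gamma-h_1\#X(\Fq)\ge0$. We have
\[
(p-1)\sum_{n=1}^{R-1}(R-n)p^{-n}\ge(p-1)\sum_{n\ge1}(R-n)p^{-n}\ge R-2.
\]
So \eqref{eq:self} and Lemma \ref{lem:intersection} give
\begin{equation}\label{eq:lower}
\begin{aligned}
S_R(\Gamma)^2&=R\,\Gamma^2+2\sum_{n=1}^{R-1}(R-n)\,\Gamma\cdot U_1^n\Gamma\\
&\ge R(r-\kappa h_1)+(R-2)\kappa h_1+\frac{2(R-1)}p\,\xi\ \ge\ \frac Rp(r+\xi)-2\kappa h_1.
\end{aligned}
\end{equation}

Suppose $\Gamma$ is not defined over $\Fq$, that is, $\Phi_1\Phi_2(\Gamma)\ne\Gamma$. Then $\Phi_1^i(\Gamma)\ne\Phi_1^j\Phi_2(\Gamma)$ for all $i,j\ge0$. Indeed, equality forces $j=i+1$ by comparing the ratios $e_1/e_2$, and $\Phi_1^i$ is injective on points. Consequently
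\[
S_R(\Gamma)\cdot U_2S_R(\Gamma)\ge R\,\Gamma\cdot U_2\Gamma\ge R\kappa h_2/4.
\]
Take $D=\Gamma+U_2\Gamma$ and $R=10$. Then
\[
S_{10}(D)^2=2S_{10}(\Gamma)^2+2S_{10}(\Gamma)\cdot U_2S_{10}(\Gamma)\ge-4\kappa h_1+5\kappa h_2\ge\kappa h_2.
\]
On the other hand $e_1(D)e_2(D)=(1+p^{-1})(1+p)h_1h_2\le3ph_1h_2$. So \eqref{eq:upper} gives $\kappa\le12p^{11}h_1$, contrary to the hypothesis. Hence $\Gamma$ is defined over $\Fq$, and so are $\tG$, $f_1$ and $f_2$.

There are at least $h_2\#X(\Fq)-r$ points $z\in\tG(k)$ with $f_2(z)\in X(\Fq)$. If such a point is not defined over $\Fq$, then $(Fz,z)$ lies on the scheme \eqref{eq:scheme} for $n=1$, away from the diagonal. The diagonal points already contribute $h_1\#X(\Fq)$ to the length, so this happens for at most $\xi$ points $z$. Therefore
\[
\#\tG(\Fq)\ge p\kappa h_2/4-(r+\xi).
\]
Finally, \eqref{eq:upper} and \eqref{eq:lower} with $R=32$ give $32(r+\xi)/p\le2\kappa h_1+4p^{32}h_1h_2\le4\kappa h_2$. Thus $r+\xi\le p\kappa h_2/8$.
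\end{proof}

\begin{rem}
When $\Gamma$ is the diagonal, the comparison of \eqref{eq:upper} and \eqref{eq:lower} is essentially the argument of Drinfeld and Vl\u{a}du\c{t} \cite{DV}, in the intersection-theoretic form given by Hallouin and Perret \cite{HP}. The terms $R\kappa h_1$ cancel in \eqref{eq:lower} because $X$ has $(p-1)\kappa/2$ rational points.
\end{rem}

For curves of large degree we need two further results. The first says that $\rho$ has few branch points.

\begin{lem}\label{lem:branch}
Let $\Gamma$ be a separable $G$-curve with $\kappa/(2p^{32})\le h_1\le h_2$. Then the number $m$ of branch points of $\rho\colon\tG\to C$ satisfies $m\ll h_2N^{-1/4}$.
\end{lem}

\begin{proof}
Let $x\in C$ be a branch point, and let $e(x)\le N$ be the ramification index of $\rho$ over $x$. Then $\varphi_1(x)$ is a cusp. Let $n(x)$ be the ramification index of $\varphi_1$ at $x$, so that $\sum_xn(x)\le6h_1$. The map $\varphi_1\rho$ factors through $X\to X/G$, whence $n(x)e(x)\ge N/n_0\ge N/4$. So at most $24h_1N^{-1/4}$ branch points have $e(x)<N^{3/4}$.

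Let $m'$ be the number of remaining branch points, and let $t\ge m'|G|/N$ be the number of points of $\tG$ above them. These points map into the set $Z\subset Y$ of pairs of cusps fixed by a subgroup of $G$ of order at least $N^{3/4}$.

We claim that $|Z|\le N^{7/2}$. There are at most $N^2$ choices for the first cusp. Its stabilizer is cyclic of order at most $N$, so it has at most $N^{1/4}$ subgroups $I$ of order at least $N^{3/4}$. For each $I$, the group $\alpha I\alpha^{-1}$ is generated by a transvection of order $|I|$. It fixes exactly $N^2/|I|\le N^{5/4}$ vectors, and hence at most $N^{5/4}$ cusps. This proves the claim.

The multiplicity of $\Gamma$ at a point is at least the number of branches there. So \eqref{eq:adjunction} and Cauchy--Schwarz give $t^2\le|Z|(t+2\delta)$, and therefore $t\le|Z|+\sqrt{2\delta|Z|}$. By \eqref{eq:self} and the hypothesis, $\delta\ll h_2^2$. Thus
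\[
m'\ll t/N^2\ll N^{3/2}+h_2N^{-1/4}.
\]
Since $N^3\ll h_2$, the lemma follows.
\end{proof}

The second result is a lower bound for the Seshadri constant of $K_Y$ at generic points of $\Gamma$ and of its Frobenius translates.

\begin{prop}\label{prop:jets}
Let $\Gamma$ be a separable $G$-curve, and let $a,n$ be positive integers with
\[
208\,pa^2n\le\min(h_2,|G|).
\]
Let $\Omega\supset k$ be an algebraically closed field. Let $P\subset Y(\Omega)$ be a $G$-stable set of at most $n|G|$ points, each of the form $\Phi_1^i\Phi_2^j(y)$ with $i,j\ge0$ and $y\in\Gamma(\Omega)\setminus\Gamma(k)$. Then for all sufficiently large $w$, the map
\[
H^0(Y_\Omega,\omega_Y^{\otimes w})\longrightarrow\bigoplus_{z\in P}\omega_Y^{\otimes w}\otimes\calO_z/\mathfrak m_z^{aw}
\]
is surjective.
\end{prop}

\begin{proof}
It suffices to show that every irreducible curve $\Delta\subset Y_\Omega$ satisfies
\begin{equation}\label{eq:seshadri}
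\sum_{z\in P}\mult_z\Delta\le\frac{K_Y\cdot\Delta}{2a}.
\end{equation}
Indeed, let $D$ be the exceptional divisor of the blow-up of $Y_\Omega$ along $P$. Then \eqref{eq:seshadri} says that $K_Y-2aD$ is nef. As $K_Y-\epsilon D$ is ample for small $\epsilon>0$, the class $K_Y-aD$ is ample, and Serre vanishing gives the result.

Since $P$ is $G$-stable, we may replace $\Delta$ by the union of its $G$-translates. So let $\Delta$ be a $G$-curve over $\Omega$ that meets $P$. Put $e=e_1(\Delta)+e_2(\Delta)$ and $h=\min(h_2,|G|)$. We claim that $e\ge h/(12p)$. Let $\Delta_0$ be a component through a point $\Phi_1^i\Phi_2^j(y)$ of $P$. There are three cases.
\begin{itemize}
\item \emph{$\Delta_0$ is a fiber.} The coordinates of the points of $P$ are not $k$-points, so their stabilizers in $G$ are trivial. Hence $e=|G|$.
\item \emph{$\Delta_0$ is defined over $k$.} Then it contains the image under $\Phi_1^i\Phi_2^j$ of a component of $\Gamma$, so $\Delta=\Phi_1^i\Phi_2^j(\Gamma)$. The map $\Gamma\to\Delta$ is purely inseparable. Its degree is at most $q^j$, the inseparable degree of $F^jf_2$. Hence $e_2(\Delta)\ge h_2$.
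\item \emph{$\Delta_0$ is neither a fiber nor defined over $k$.} Some automorphism of $\Omega/k$ moves $\Delta_0$. It does not change the numerical class, because $\mathrm{NS}(Y_k)=\mathrm{NS}(Y_\Omega)$. So $\Delta_0^2\ge0$. By Lemma \ref{lem:intersection} and \eqref{eq:hodge}, both applied over $\Omega$,
\[
\kappa e_1(\Delta_0)/2\le(\Delta_0+U_1\Delta_0)^2\le6p\,e_1(\Delta_0)e_2(\Delta_0).
\]
Hence $e\ge\kappa/(12p)\ge|G|/(12p)$.
\end{itemize}
This proves the claim.

Every component of $\Delta$ dominates $X$ under some projection, so it has geometric genus at least $2$. By \eqref{eq:hodge} and \eqref{eq:adjunction},
\[
\sum_{z\in P\cap\Delta}(\mult_z\Delta-1)^2\le e^2+\kappa e.
\]
We have $|P|\le n\kappa$ and $K_Y\cdot\Delta=\kappa e$. Cauchy--Schwarz now gives
\[
\frac{\sum_{z\in P}\mult_z\Delta}{K_Y\cdot\Delta}\le\frac ne+\sqrt{\frac n\kappa+\frac ne}\le\frac{12pn}h+\sqrt{\frac{13pn}h}\le\frac1{2a}.\qedhere
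\]
\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollaries \ref{cor:global}, \ref{cor:image}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E_1,E_2$ be $N$-congruent, not both isotrivial, and not isogenous over $K$. We must show that $N\ll\gon(B)$, and we may assume $N\ge12$.

If one of the curves is isotrivial, then the absolute Galois group of $\bar k(B)$ acts on its $N$-torsion through a group of order at most $24$. Lemma \ref{lem:index}, applied to the other curve, gives $N^3\ll\gon(B)$. So we assume that both are non-isotrivial. In Steps 1--4 we also assume that they are not isogenous over $\bar K$. Step 5 treats the remaining case.

\medskip
\textbf{Step 1: \emph{from a congruence to a $G$-curve.}}
We may take $k$ algebraically closed. Replace $B$ by a cover of degree at most $48^2$ on which $E_1[n_0]$ and $E_2[n_0]$ are trivial. This multiplies the gonality by at most $48^2$. Since $n_0$ is a prime power, the two curves are now congruent modulo $\operatorname{lcm}(N,n_0)$. So we may assume that $n_0$ divides $N$.

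Suppose $j(E_i)\in K^p$. As $X(n_0)$ is separable over the $j$-line, the point of $X(n_0)^\circ(K)$ given by $E_i$ is then defined over $K^p$. Hence $E_i\cong E'^{(p)}$ for an elliptic curve $E'/K$. The Frobenius isogeny $E'\to E_i$ is an isomorphism on $N$-torsion, so we may replace $E_i$ by $E'$. This divides the degree of the $j$-invariant by $p$. After finitely many such steps, neither $j$-invariant lies in $K^p$.

Choose level $N$ structures on $E_1$ and $E_2$ over $K^{\sep}$. They give points $x_1,x_2\in X(K^{\sep})$ and two Galois representations with values in $G$. By hypothesis, the second representation is the conjugate of the first by some $\alpha\in\GL_2(\ZZ/N)$. We use this $\alpha$ in Setup \ref{setup}. Then every Galois conjugate of $(x_1,x_2)\in Y(K^{\sep})$ is a $G$-translate of it.

Let $\Gamma_0\subset Y$ be the closure over $k$ of $(x_1,x_2)$, and let $\Gamma$ be the union of its $G$-translates. This $G$-curve is separable because $dj(E_1)$ and $dj(E_2)$ are non-zero. The image of $(x_1,x_2)$ in $C=\tG/G$ is Galois invariant, so it defines a non-constant map $B\to C$. It therefore suffices to prove that $N\ll d$, where $d=\gon(C)$.

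Let $g$ be the genus of $C$. Exchanging $E_1$ and $E_2$ if necessary, we assume $h_1\le h_2$. Let $G_0$ be the stabilizer of $\Gamma_0$, so that $\Gamma_0$ has degrees $h_i'=h_i|G_0|/|G|$ and $C=\tG_0/G_0$.

\medskip
\textbf{Step 2: \emph{the case of small degree.}}
Suppose $h_1'\le\kappa/(2p^{32})$. By Proposition \ref{prop:small}, $\Gamma_0$ is defined over $\Fq$. Hence so are $C$, $\varphi_1$ and $\varphi_2$, and
\[
\#C(\Fq)\ge\frac{p\kappa h_2'}{8|G_0|}=\frac{p\kappa h_2}{8|G|}\ge\frac{ph_2}8.
\]
Lemma \ref{lem:points} gives $h_2\le10pd$.

By Riemann--Hurwitz and \eqref{eq:self} for $\Gamma_0$,
\[
|G_0|(2g-2)\le\deg\omega_{\tG_0}\le\kappa h_2'+\kappa h_1'+2h_1'h_2'\le3\kappa h_2'.
\]
So $2g-2\le12h_2$. Let $U\subset C$ be the complement of the at most $12h_2$ points sent to a cusp by $\varphi_1$ or $\varphi_2$.

The universal elliptic curve descends to $X^\circ/G$. Let $\calE_1,\calE_2$ be its pullbacks to $U/\Fq$ under $\varphi_1,\varphi_2$. Their fibers at the image of $(x_1,x_2)$ are $E_1,E_2$ over $\bar K$, so they are non-isotrivial and their geometric generic fibers are not isogenous. They are semistable, since their $n_0$-torsion is geometrically trivial.

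On the preimage of $U$ in $\tG_0$ we have universal level structures $\lambda_1,\lambda_2$. The isomorphism $\lambda_2^{-1}\alpha\lambda_1$ is $G_0$-invariant. It is defined over $\Fq$, because Frobenius acts on $M_N$ by a scalar. So it descends to an isomorphism $\calE_1[N]\cong\calE_2[N]$ over $U$. Lemma \ref{lem:weil} with $b=24h_2$ now gives
\[
N\le960\,ph_2\le9600\,p^2d.
\]

\medskip
\textbf{Step 3: \emph{the case of large degree; a generically generated bundle on $\PP^1$.}}
Suppose instead that $h_1'>\kappa/(2p^{32})$. Then Lemma \ref{lem:branch} applies to $\Gamma$, and $N^3\ll\min(h_2,|G|)$. We will prove that $N^3\ll d$.

Put $\epsilon=1/(4q^4)$. Let $R$, $T$ and $b_0,\dots,b_{2R}$ be the integers given by Proposition \ref{prop:bundle} for $\eta=\epsilon/4$. They depend only on $p$. Put $a=2T$ and $n=(2R+1)^2d$. If $208pa^2n>\min(h_2,|G|)$, then $N^3\ll d$. So we may assume
\begin{equation}\label{eq:assume}
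208\,pa^2n\le\min(h_2,|G|),
\end{equation}
and it is enough to deduce that $N\ll1$.

Let $s$ be a large integer, to be chosen below, and put $w=q^s/T$. Proposition \ref{prop:bundle} provides the divisor and the vector bundle
\[
\Theta=\sum_{i=0}^{2R}b_i\Lambda_{s-i},\qquad\calA=\pr_{1*}\bigl(\pr_2^*\omega_X^{\otimes w}|_\Theta\bigr),
\]
where $\Lambda_j=\{(F^jy,y):y\in X\}\subset X\times X$. The divisor $\Theta$ is stable under the diagonal action of the $\Fq$-automorphisms of $X$. Hence $\calA\boxtimes\calA$ is a $G$-equivariant bundle on $Y$, and $\calJ=f^*(\calA\boxtimes\calA)$ is a $G$-equivariant bundle on $\tG$. Since $h_1\le h_2$, we have
\begin{equation}\label{eq:J}
\rk\calJ\le4q^{2s},\qquad\frac{\deg\calJ}{\rk\calJ}\le(h_1+h_2)\frac{(1+\epsilon)\kappa}4\le\frac{(1+\epsilon)\kappa h_2}2.
\end{equation}

For a point $x$ of $X$, let $\Theta_x\subset X$ be the fiber of $\Theta$ over $x$ under $\pr_1$. The fiber of $\calA\boxtimes\calA$ at $(x,x')$ is $H^0(\Theta_x\times\Theta_{x'},\omega_Y^{\otimes w})$. Restriction of sections thus gives a $G$-equivariant map $H^0(Y,\omega_Y^{\otimes w})\to H^0(\tG,\calJ)$.

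Let $\pi\colon C\to\PP^1$ have degree $d$. It is separable by minimality. For a $G$-equivariant vector bundle $\calE$ on $\tG$, put
\[
\calE^\flat=\pi_*\bigl((\rho_*\calE)^G\bigr).
\]
This is a vector bundle on $\PP^1$. The functor $\calE\mapsto\calE^\flat$ is left exact, and it is exact at the generic point. The map $\rho^*(\rho_*\calE)^G\to\calE$ is generically an isomorphism, so Riemann--Roch on $C$ gives
\begin{equation}\label{eq:chi}
\chi(\calE^\flat)\le\frac{\deg\calE}{|G|}-(g-1)\rk\calE.
\end{equation}

Put $W=H^0(Y,\omega_Y^{\otimes w})^G$. \emph{We claim that for large $s$, the image of $W$ in $H^0(\PP^1,\calJ^\flat)$ generates $\calJ^\flat$ at the generic point.}

Let $\Omega$ be an algebraic closure of $k(\PP^1)$, and let $Z\subset\tG(\Omega)$ be the geometric generic fiber of $\pi\rho$. It consists of $d|G|$ reduced points, $G$ acts freely on it, and $f$ is injective on it. For $z\in Z$ put $\Xi_z=\Theta_{f_1(z)}\times\Theta_{f_2(z)}\subset Y_\Omega$. We must show that
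\begin{equation}\label{eq:restriction}
H^0(Y_\Omega,\omega_Y^{\otimes w})\longrightarrow\bigoplus_{z\in Z}H^0(\Xi_z,\omega_Y^{\otimes w})
\end{equation}
is surjective on $G$-invariants. As $G$ permutes the summands freely, every invariant of the target has the form $\sum_{\gamma\in G}\gamma v$. So it suffices to show that \eqref{eq:restriction} itself is surjective.

Consider the set
\[
P=\{\Phi_1^i\Phi_2^jf(z):\ z\in Z,\ 0\le i,j\le2R\},
\]
which does not depend on $s$. Its points are distinct for distinct triples $(z,i,j)$. To see this, note that $f_1(z)$ and $f_2(z)$ correspond to embeddings $k(X)\to k(\PP^1)^{\sep}$ whose images are not contained in the $p$th powers, because $\Gamma$ is separable. Thus $F^if_1(z)=F^{i'}f_1(z')$ forces $i=i'$, and similarly for $f_2$.

The scheme $\Xi_z$ is supported at points of the form $F^{-s}\Phi_1^i\Phi_2^jf(z)$. So the $\Xi_z$ are pairwise disjoint and supported on $F^{-s}(P)$. The multiplicities of $\Theta_{f_1(z)}$ and $\Theta_{f_2(z)}$ are the numbers $b_iq^{s-i}\le q^s$. Hence at each of its points, the ideal of $\Xi_z$ contains $\mathfrak m^{2q^s}=\mathfrak m^{aw}$.

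By \eqref{eq:assume} and Proposition \ref{prop:jets}, for large $s$ the sections of $\omega_Y^{\otimes w}$ take arbitrary values modulo $\mathfrak m^{aw}$ at the points of $P$. The same then holds for $F^{-s}(P)$. Indeed, this set is the conjugate of $P$ under the automorphism $u\mapsto u^{1/q^s}$ of $\Omega$, and $Y$ is defined over $\Fq$. This proves the claim. We fix such an $s$.

\medskip
\textbf{Step 4: \emph{differentiating along $\PP^1$.}}
For a vector bundle $\calE$ on a smooth variety $V$, let $\calP(\calE)$ be its bundle of first-order principal parts. It is an extension of $\calE$ by $\calE\otimes\Omega^1_V$. Every section of $\calE$ has a $1$-jet, which is a section of $\calP(\calE)$.

Put $\calB_Y=F^{s-2}_*\omega_Y^{\otimes w}$ and $\calB=f^*\calB_Y$. By \eqref{eq:J},
\begin{equation}\label{eq:B}
\rk\calB=q^{2s-4}\ge\epsilon\rk\calJ.
\end{equation}
Since $b_2\ge2$, the divisor $\Theta$ contains $2\Lambda_{s-2}$, which is the preimage of twice the diagonal of $X$ under $\mathrm{id}\times F^{s-2}$. So $\Theta\times\Theta$, viewed in $Y\times Y$, contains the preimage under $\mathrm{id}\times F^{s-2}$ of the first infinitesimal neighborhood of the diagonal of $Y$. Restriction to this subscheme is a surjection $\calA\boxtimes\calA\to\calP(\calB_Y)$. Pulling back, we obtain a $G$-equivariant map
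\[
\psi\colon\calJ\longrightarrow f^*\calP(\calB_Y)\longrightarrow\calP(\calB).
\]
A section of $\omega_Y^{\otimes w}$ determines a section of $\calJ$ and a section of $\calB$. By construction, $\psi$ sends the first to the $1$-jet of the second.

The image of $\psi$ surjects onto $\calB$, and it contains the subsheaf $\calB\otimes f_2^*\omega_X$ of $\calB\otimes\omega_{\tG}$. So $\psi$ is generically surjective, and its kernel $\calK$ satisfies
\begin{equation}\label{eq:K}
\rk\calK+2\rk\calB=\rk\calJ,\qquad\deg\calK+2\deg\calB\le\deg\calJ-\kappa h_2\rk\calB.
\end{equation}

Let $\calM\subset\calJ^\flat$ be the subsheaf generated by $W$. It has full rank by Step 3. It is a globally generated bundle on $\PP^1$, so $\chi(\calM)\ge0$.

Over the open subset of $\PP^1$ where $\pi\rho$ is \'etale, there is a natural identification $\calP(\calB)^\flat=\calP(\calB^\flat)$, compatible with $1$-jets. Under it, $\psi$ sends an element of $W$ to the $1$-jet of a global section of $\calB^\flat$. That jet is a regular section of $\calP(\calB^\flat)$ on all of $\PP^1$, including the branch points. Hence $\psi$ induces a map $\calM\to\calP(\calB^\flat)$. Its image has full rank in $\calP(\calB^\flat)$, and its kernel is a subsheaf of full rank in $\calK^\flat$. Since $\deg\omega_{\PP^1}<0$, we obtain
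\[
0\le\chi(\calM)\le\chi(\calK^\flat)+\chi\bigl(\calP(\calB^\flat)\bigr)\le\chi(\calK^\flat)+2\chi(\calB^\flat).
\]
By \eqref{eq:chi} and \eqref{eq:K}, this implies
\[
|G|(g-1)\rk\calJ\le\deg\calJ-\kappa h_2\rk\calB.
\]
Divide by $\rk\calJ$ and use \eqref{eq:J} and \eqref{eq:B}. The result is
\begin{equation}\label{eq:genus}
|G|(2g-2)\le(1-\epsilon)\kappa h_2.
\end{equation}

Let $m$ be the number of branch points of $\rho$. Riemann--Hurwitz for the separable map $f_2$ and the tame map $\rho$ gives
\[
\kappa h_2\le\deg\omega_{\tG}\le|G|(2g-2+m).
\]
Together with \eqref{eq:genus}, this shows that $m\ge\epsilon\kappa h_2/|G|\ge\epsilon h_2$. But $m\ll h_2N^{-1/4}$ by Lemma \ref{lem:branch}. Therefore $N\ll1$, as required.

\medskip
\textbf{Step 5: \emph{curves that become isogenous over $\bar K$.}}
Return to the original $k$, $B$ and $N$, and suppose that $E_1$ and $E_2$ are isogenous over $\bar K$. As they are non-isotrivial, the homomorphisms between them over $\bar K$ form a free $\ZZ$-module of rank one. These homomorphisms are defined over $K^{\sep}$, and the Galois group acts on them through a character $\theta$ with values $\pm1$. By assumption there is a $\sigma$ with $\theta(\sigma)=-1$. Let $A\in\GL_2(\ZZ/N)$ be its matrix on $E_1[N]$.

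Let $H\subset\SL_2(\ZZ/N)$ be the image of $\ker\theta\cap\Gal(K^{\sep}/Kk^{\sep})$ acting on $E_1[N]$. By Lemma \ref{lem:index}, its index is at most $120p\gon(B)$. An element of $\sigma\ker\theta$ has opposite traces on the Tate modules of $E_1$ and $E_2$, and these traces are congruent modulo $N$. Hence
\begin{equation}\label{eq:trace}
2\tr(Au)=0\text{ in }\ZZ/N\qquad\text{for all }u\in H.
\end{equation}

Let $I\subset\ZZ/N$ be the ideal generated by the elements $\det(v,Av)$, for $v\in(\ZZ/N)^2$. Modulo $I$, the matrix $A$ is an invertible scalar. So \eqref{eq:trace} with $u=1$ shows that $4\in I$. By the Chinese remainder theorem, $I$ is generated by a single element $\det(v,Av)$.

Let $u$ be the transvection $x\mapsto x+\det(v,x)v$. There is an integer $j$ with $1\le j\le120p\gon(B)$ and $u^j\in H$. We have $\tr(Au^j)=\tr A+j\det(v,Av)$. So \eqref{eq:trace} gives $2jI=0$, and $N$ divides $8j$. Thus $N\le960p\gon(B)$.
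\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Write $K=k(B)$, where $k$ is the constant field of $K$. The function $t$ has degree at most $d$ on $B$, so $\gon(B)\le d$. Now Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:image}]
Take $c'(p)=\max(c(p),60p)$, so that $l\ge5$ and $l\ne p$. By Lemma \ref{lem:index}, the Galois image on each $E_i[l]$ has index less than $l$ in $\SL_2(\FF_l)$. It therefore contains every element of order $l$, and so it equals $\SL_2(\FF_l)$.

Suppose that the image on $E_i[l]\times E_j[l]$ is a proper subgroup of $\SL_2(\FF_l)^2$ for some $i\ne j$. By Goursat's lemma, the two projective representations differ by an automorphism of $\PSL_2(\FF_l)$. Every such automorphism is conjugation by an element of $\GL_2(\FF_l)$. So $E_j$ is $l$-congruent to a twist of $E_i$ by a character of order at most $2$. By Theorem \ref{thm:main}, $E_i$ and $E_j$ are isogenous over $\bar K$, a contradiction.

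Finally, a subgroup of a product of finite perfect groups that surjects onto every pair of factors is the whole product \cite[Lemma 5.2.2]{ribet}.
\end{proof}

\appendix
\section{Graphs of Frobenius and a bundle of small slope}\label{app}

Let $X/\Fq$ be a smooth, projective, geometrically connected curve with $\kappa=\deg\omega_X>0$. For $j\ge0$ put $\Lambda_j=\{(F^jy,y):y\in X\}\subset X\times X$. This is a smooth curve, of degree $q^j$ over the first factor and degree $1$ over the second. The direct image of its structure sheaf under $\pr_1$ is $F^j_*\calO_X$, whose slope tends to $\kappa/2$. When $X$ has many rational points, the curves $\Lambda_j$ meet often, and a suitable combination of them gives about half that slope.

\begin{prop}\label{prop:bundle}
Let $\eta>0$. There are an integer $R\ge2$, a power $T$ of $q$, and integers $b_0,\dots,b_{2R}$ with $0\le b_i\le p^i$ and $b_2\ge2$, all depending only on $p$ and $\eta$, with the following property. Suppose $\#X(\Fq)\ge(p-1)\kappa/2$. Let $s\ge2R$ satisfy $q^s\ge T$, and put
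\[
w=q^s/T,\qquad\Theta=\sum_{i=0}^{2R}b_i\Lambda_{s-i},\qquad\calA=\pr_{1*}\bigl(\pr_2^*\omega_X^{\otimes w}|_\Theta\bigr).
\]
Then $\calA$ is a vector bundle on $X$ with
\[
q^s\le\rk\calA\le2q^s,\qquad\frac{\deg\calA}{\rk\calA}\le\Bigl(\frac14+\eta\Bigr)\kappa.
\]
\end{prop}

\begin{proof}
Let $R\ge2$ be a power of $p$. Put $a_0=1$ and
\[
a_i=\Bigl(1-\frac1p\Bigr)\min\Bigl(1,\,2-\frac iR\Bigr)\qquad(1\le i\le2R),
\]
and set $b_i=p^ia_i$. These are integers, because $R$ divides $p^{i-1}$ for $i>R$. They satisfy $0\le b_i\le p^i$ and $b_2=p(p-1)\ge2$. Write $A(z)=\sum_ia_iz^i$ and $b=\sum_ib_i$.

The divisor $\Theta$ is finite and flat over the first factor. So $\calA$ is a vector bundle of rank $\sum_ib_iq^{s-i}=q^sA(1/p)$. We have $1\le A(1/p)\le2$, and the terms with $i\le R$ show that
\begin{equation}\label{eq:rank}
A(1/p)\ge1+\frac{1-p^{-R}}p\ge\Bigl(1+\frac1p\Bigr)(1-p^{-R}).
\end{equation}

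The degrees of $\Theta$ over the two factors are $\rk\calA$ and $b$. Riemann--Roch and adjunction give
\[
\chi(\calA)=w\kappa b-\tfrac12\Theta^2-\tfrac12\kappa(\rk\calA+b).
\]
Since $\deg\calA=\chi(\calA)+\frac12\kappa\rk\calA$, it follows that
\begin{equation}\label{eq:degree}
\deg\calA\le-\tfrac12\Theta^2+w\kappa b.
\end{equation}

We have $\Lambda_j^2=-q^j\kappa$. If $j>j'$ and $x\in X(\Fq)$, then $\Lambda_j$ and $\Lambda_{j'}$ meet at $(x,x)$ with multiplicity $q^{j'}$. So $\Lambda_j\cdot\Lambda_{j'}\ge q^{j'}(p-1)\kappa/2$. Therefore $-\Theta^2\le q^s\kappa Q$, where
\[
Q=\sum_ia_i^2-(p-1)\sum_{i<j}a_ia_jp^{i-j}.
\]
On the unit circle there is the identity
\[
1-(p-1)\operatorname{Re}\sum_{n\ge1}\Bigl(\frac zp\Bigr)^n=\frac{p+1}{2p}\cdot\frac{|1-z|^2}{|1-z/p|^2}.
\]
Multiply it by $|A(z)|^2$ and integrate against the Haar probability measure. This gives
\[
Q=\frac{p+1}{2p}\,\Bigl\|\frac{(1-z)A(z)}{1-z/p}\Bigr\|_2^2.
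\]
By the choice of the $a_i$,
\[
\frac{(1-z)A(z)}{1-z/p}=1-\frac{1-1/p}{1-z/p}\cdot\frac1R\sum_{i=R+1}^{2R}z^i.
\]
The second term on the right is a power series without constant term, so it is orthogonal to $1$. Its squared norm is at most $1/R$, since $|1-z/p|\ge1-1/p$ on the circle. Thus $Q\le\frac12(1+1/p)(1+1/R)$. With \eqref{eq:rank} and \eqref{eq:degree} we conclude that
\[
\frac{\deg\calA}{\rk\calA}\le\Bigl(\frac{1+1/R}{4(1-p^{-R})}+\frac bT\Bigr)\kappa.
\]
It remains to choose first $R$ and then $T$ sufficiently large.
\end{proof}

\begin{rem}
The initial multiplicities $1,\ p-1,\ p(p-1),\dots$ are those of the components of the reduction of $X_0(p^n)$ modulo $p$ \cite[\S13.4]{KM}. The slow decay of the $a_i$ is what brings the slope down to about $\kappa/4$. Separation of points by sections is a standard source of lower bounds for gonality, as in \cite{BDELU}, and Frobenius thickenings of points are used to separate jets in \cite{MS}.
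\end{rem}

\end{document}
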